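# Contact type rational homology spheres in 4-space: Seifert rigidity and hyperbolic examples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mark and Tosun proved that no positively oriented Brieskorn homology sphere is a hypersurface of contact type in standard symplectic $\mathbb R^4$. We extend this to every Seifert fibred rational homology sphere other than $S^3$, with either orientation. We also show that the Seifert hypothesis cannot be dropped. Infinitely many hyperbolic integer homology spheres are contact type hypersurfaces in $\mathbb R^4$, and they bound contractible rationally convex domains in $\mathbb C^2$. This answers a question of Mark and Tosun and disproves a conjecture of Chen.

## 1. Introduction

A hypersurface in $(\mathbb R^4,\omega_{\rm std})$ has *contact type* if some Liouville vector field defined near it is transverse to it. For $p\ge2$ put
$$M_p=M\left(-1;\tfrac{p-1}p,\tfrac1p,\tfrac1p\right).$$

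### Previous results

- Mark and Tosun [MT] proved that no Brieskorn homology sphere $\Sigma(a_1,\dots,a_n)$, oriented as a singularity link, has a contact type embedding. Nemirovski and Siegel [NS] had excluded $M_2$. The manifolds $M_p$ with $p\geq3$ bound Stein domains in $\mathbb C^2$, and their case was left open in [MT].
- Cavallo and Matkovič classified the fillable contact structures on negative definite Seifert spaces and gave a Floer-theoretic embedding obstruction for them [CM1]. They also showed that negative-twisting tight structures on indefinite Seifert spaces have nonzero reduced contact invariant [CM2], which obstructs embedding by [MT].
- Alfieri, Cavallo and Matkovič [ACM] proved that $-\Sigma(a_1,a_2,a_3)$ has no rational homology ball symplectic filling. For $-\Sigma(a_1,\dots,a_n)$ with $n\ge4$, they proved this for contact structures without half convex Giroux torsion. Under the same assumption, they showed that the $M_p$ are the only indefinite Seifert spaces over $S^2$ with at least three singular fibres that bound pseudoconvex domains in $\mathbb C^2$.

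Chen [Ch, Conjecture 5.1] conjectured that $S^3$ is the only rational homology sphere bounding a rationally convex domain in $\mathbb C^2$. Mark and Tosun [MT, §1] asked whether any rational homology sphere other than $S^3$ has a contact type embedding in $\mathbb R^4$.

### New results

**Theorem A.** *If a Seifert fibred rational homology sphere $Y$ is diffeomorphic to a contact type hypersurface in $(\mathbb R^4,\omega_{\rm std})$, then $Y\cong S^3$.*

There is no hypothesis on the orientation, the contact structure, the number of singular fibres, or the orientability of the base. In particular, the theorem covers all Brieskorn spheres with both orientations. It also covers all the manifolds $M_{p,\ell}$ in the question that ends [MT], including $M_p=M_{p,1}$.

Now let $K\subset S^1\times S^2$ be a knot generating the first homology, with a reference framing. Let $W_m(K)$ be the contractible manifold obtained from $S^1\times B^3$ by attaching a 2-handle along $K$ with framing $m$.

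**Theorem B.** *For every such $K$ and all sufficiently negative $m$, the manifold $W_m(K)$ has a Weinstein structure that embeds symplectically in $(\mathbb R^4,\omega_{\rm std})$. It is also diffeomorphic to a strictly pseudoconvex, rationally convex domain in $\mathbb C^2$.*

*Consequently, infinitely many hyperbolic integer homology spheres are contact type hypersurfaces in $\mathbb R^4$ and bound rationally convex domains in $\mathbb C^2$.*

Thus the answer to the question of Mark and Tosun is yes, and Chen's conjecture is false. We do not settle Gompf's conjecture, which concerns Brieskorn spheres bounding domains that are merely pseudoconvex.

Sections 2–6 prove Theorem A. Section 7 proves Theorem B and can be read independently. Contact structures are cooriented, and contact manifolds carry the contact orientation.

## 2. Liouville cobordisms to the sphere

Write $(Y,\xi)\prec S^3$ if there is a Liouville cobordism with concave end $(Y,\xi)$ and convex end $(S^3,\xi_{\rm std})$. Call a closed connected $(Y,\xi)$ **admissible** if it has an exact filling and $(Y,\xi)\prec S^3$. Admissible structures are fillable, hence tight.

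We use the theorem of Gromov, Eliashberg and McDuff [Gr, El, Mc]: an exact filling of $(S^3,\xi_{\rm std})$ is diffeomorphic to $B^4$, and its completion is symplectomorphic to standard $\mathbb R^4$.

**Lemma 2.1.**

(a) *A contact type rational homology sphere in $\mathbb R^4$ is admissible.*

(b) *Let $(Y,\xi)$ be admissible, with cobordism $Z$, and let $W$ be any exact filling. Then $W\cup_YZ\cong B^4$. In particular, $Y$ embeds smoothly in $S^4$ and $\chi(W)\ge1-b_1(Y)$. If $b_1(Y)=0$, then $W$ is a rational homology ball.*

(c) *If $(Y,\xi)\prec S^3$, every contact form for $\xi$ has a contractible closed Reeb orbit.*

(d) *An admissible connected sum of lens spaces and copies of $S^1\times S^2$ has no summand $L(p,q)$ with $p\ge2$.*

*Proof.* (a) Since $H^1(Y;\mathbb R)=0$, the local Liouville form differs from the standard primitive of $\omega_{\rm std}$ by an exact form. It therefore extends to a global primitive that is standard away from $Y$. By Stokes' theorem, the Liouville field points out of the region bounded by $Y$. This region is an exact filling, and its complement in a large ball is the required cobordism.

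(b) After rescaling and inserting a piece of symplectization, $W\cup Z$ is an exact filling of $S^3$, so it is a ball. Mayer–Vietoris gives $H_j(Y)\cong H_j(W)\oplus H_j(Z)$ for $j=1,2$. Alexander duality gives $b_3(W)=0$. The remaining claims follow.

(c) This is proved in [GZ]; see also [CW, Theorem 1.3].

(d) The manifold is a contact connected sum of tight summands [Co]. Tight structures on lens spaces and on $S^1\times S^2$ are Stein fillable. By (b), the boundary connected sum of these fillings embeds in $B^4$, and hence so does each summand of $Y$. By Hantzsche's theorem, a rational homology sphere in $S^4$ has first homology of the form $G\oplus G$. This excludes $L(p,q)$. ∎

## 3. Conventions and quoted results

A Seifert rational homology sphere other than $S^3$, a lens space or $\mathbb{RP}^3\#\mathbb{RP}^3$ has a fibration $\pi:Y\to B$, with $n$ singular fibres, satisfying
$$B=S^2\text{ and }n\ge3,\qquad\text{or}\qquad B=\mathbb{RP}^2\text{ and }n\ge2.\tag{$*$}$$

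For $B=S^2$, write $Y=M(e_0;r_1,\dots,r_n)$ with $r_i\in(0,1)$. This is surgery on an $e_0$-framed unknot and $n$ meridians with coefficients $-1/r_i$. Put $e=e_0+\sum r_i$. Then $b_1(Y)=1$ if $e=0$, and $b_1(Y)=0$ otherwise. Also
$$-Y=M(-n-e_0;1-r_1,\dots,1-r_n).$$
For $B=\mathbb{RP}^2$ we always have $b_1(Y)=0$.

Suppose $M(e_0;r_1,\dots,r_n)$ embeds smoothly in $S^4$.

**(S1)** [IM, Theorem 1.1] If $e<0$, then $-e_0\le(n+1)/2$. If moreover $n=3$ and $e_0=-2$, the manifold is $-M_p$ for some $p\geq2$.

**(S2)** [Do] If $e=0$, the $r_i$ can be partitioned into pairs $\{r,1-r\}$.

**Slopes.** On the boundary of a fibred solid torus, the fibre has slope $\infty$. The denominator of a slope is its intersection number with the fibre. We choose signs so that dividing slopes increase as one moves away from the core. Our slopes are thus the negatives of those in [MT]. For $B=S^2$, the meridian slopes measured with a global section are congruent to the $r_i$ modulo 1 and sum to $e$. We write $(r,\sigma]$ for the arc of the circle $\mathbb R\cup\{\infty\}$ running from $r$ to $\sigma$ in the increasing direction.

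We use convex surface theory as in [H1], and in particular the following facts. Let $V$ be a tight solid torus with meridian slope $r$ and convex boundary of dividing slope $\sigma$.

**(T1)** [H1] The dividing slopes of boundary-parallel convex tori in $V$ are exactly the rational slopes in $(r,\sigma]$. Each occurs on a torus with two dividing curves.

**(T2)** [H1, DG] Suppose $\partial V$ has two dividing curves, and let $r'$ be a Farey neighbour of $\sigma$. There is a unique tight solid torus $V'$ with the same boundary and with meridian $r'$. If $r\in(r',\sigma)$, then $V$ is obtained from $V'$ by a negative contact surgery on its core, and hence by Legendrian surgery on a link. This link has at least two components if the two meridians intersect more than once.

A *mixed torus* is a convex torus with a basic slice on each side, such that the union of the two slices is virtually overtwisted.

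**(T3)** (Christian–Menke [ChM, Theorem 1.1]) Let $W$ be an exact filling of a contact manifold containing a mixed torus $T$. Then $W$ is obtained from a possibly disconnected exact filling $W^\circ$ by attaching a round symplectic 1-handle, which is a Weinstein 1-handle followed by a Weinstein 2-handle. The contact manifold $\partial W^\circ$ is obtained by cutting along $T$ and gluing in two tight solid tori. Their common meridian slope is a Farey neighbour of the dividing slope of $T$.

Finally, the *twisting* of a Legendrian regular fibre is its contact framing minus its fibre framing. We allow isotopies of the contact structure when speaking of such fibres. Stabilization lowers twisting by one. So either some Legendrian regular fibre has twisting $0$, or the maximal twisting is negative.

## 4. Negative twisting

**Proposition 4.1.** *An admissible Seifert rational homology sphere satisfying $(*)$ has a Legendrian regular fibre of twisting $0$.*

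The normal form in the proof follows ideas of Giroux, Honda, Ghiggini and Massot [Gi, H2, Gh, Mas].

*Proof.* Suppose the maximal twisting is $-t<0$. Take a regular fibre realizing it, and make $\xi$ tangent to the nearby fibres. Choose a bouquet of circles in $B$, based at the image of this fibre, whose complement consists of $n$ discs with one cone point each. Make the vertical annuli over the loops convex.

Each annulus has $2t$ dividing arcs running from one end to the other. Otherwise, Legendrian realization of a core circle would give twisting greater than $-t$. By Giroux flexibility, we may therefore assume that $\xi$ is tangent to the fibres over a regular neighbourhood $\Sigma$ of the bouquet. The map
$$\pi^{-1}(\Sigma)\to S^*\Sigma,\qquad y\mapsto d\pi(\xi_y),$$
is then a $t$-fold contact covering of the space of cooriented contact elements.

Let $V_i$ be a complementary solid torus, with meridian slope $\mu_i$ and dividing slope $\sigma_i$. A slope of denominator $q$ in $(\mu_i,\sigma_i]$ gives, by (T1), a Legendrian regular fibre of twisting $-q$. Hence
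$$\text{every slope in }(\mu_i,\sigma_i]\text{ has denominator at least }t.\tag{1}$$

On the corresponding boundary torus of $S^*\Sigma$, let $\bar f$ be the fibre and let $\bar d$ be a conormal lift of the boundary circle. This torus is convex, with two dividing curves parallel to $\bar d$. If the preimage of $\bar d$ has $k$ components, then $\sigma_i$ has denominator $t/k$. By (1), $k=1$. In particular, $\partial V_i$ has two dividing curves.

*Case $t=1$.* The slope $\infty$ is a Farey neighbour of $\sigma_i$, and by (1) it lies outside $(\mu_i,\sigma_i]$. So (T2) applies with $r'=\infty$. Filling $S^*\Sigma$ by the resulting solid tori gives the boundary of the Liouville domain $D^*\Sigma$, with corners rounded.

Each $\mu_i$ has denominator at least 2. By (T2), $Y$ has an exact filling obtained from $D^*\Sigma$ by adding at least $2n$ handles of index 2. Its Euler characteristic is at least $\chi(B)-n+2n>1$. This contradicts Lemma 2.1(b).

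*Case $t\ge2$.* On each boundary torus the covering is cyclic, and each of $\bar f$ and $\bar d$ maps to a generator of $\mathbb Z/t$. Orient both counterclockwise with respect to the complementary disc. There is a unique $0<q_i<t$ such that $q_i\bar d-\bar f$ lifts to a closed curve.

This class is the meridian of the solid torus $S^*(D^2/\mathbb Z_{q_i})$, so the covering extends over that solid torus. Call the covering solid torus $V_i'$. It is tight, because its universal cover is that of $S^*D^2$. Its two dividing curves are longitudes, because $\bar d$ is a longitude downstairs. Its meridian has denominator $q_i<t$, so by (1) it lies outside $(\mu_i,\sigma_i]$. By (T2), $V_i$ is obtained from $V_i'$ by Legendrian surgery on a possibly empty link.

Thus $Y$ is obtained by Legendrian surgery from a finite contact cover $Y_0$ of $S^*O$. Here $O$ is the closed orbifold obtained from $\Sigma$ by adding cone discs of orders $q_i$. In particular, $Y_0\prec S^3$.

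If $\chi^{\rm orb}(O)\le0$, give $O$ a flat or hyperbolic metric. Its geodesic flow has no contractible closed orbit, and neither does the lifted Reeb flow on $Y_0$. This contradicts Lemma 2.1(c).

If $\chi^{\rm orb}(O)>0$, there are two possibilities.

- $O$ is a quotient of the round sphere. The action of $O(3)$ on $S^*S^2$ lifts to unitary transformations of $S^3$. So $Y_0=(S^3,\xi_{\rm std})/G$ for a finite group $G\subset U(2)$. The minimal resolution of $\mathbb C^2/G$ deforms to a Stein filling [BO].
- $O$ is a bad orbifold. Then $Y_0$ is $S^3$ or a lens space. Its contact structure is tangent to a Seifert fibration, so it can be perturbed to a transverse one and is tight [Mas, Theorem A]. It is therefore filled by a Stein linear plumbing [H1].

In both cases, $Y_0$ is a rational homology sphere with a Stein filling $X_0$ such that $b_2(X_0)>0$ unless $Y_0=S^3$. Attaching the surgery handles gives a Stein filling of $Y$, and each handle increases $b_2$ by one. Since $Y\ne S^3$, this filling has $b_2>0$. This contradicts Lemma 2.1(b). ∎

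## 5. Zero twisting

Let $X$ generate rotation of the fibres, with period 1. If $B=\mathbb{RP}^2$, then $X$ is defined only up to sign. Call $\xi$ *invariant* if $X$ preserves it.

An invariant structure has an invariant contact form $\alpha$. The function $u=\alpha(X)$ descends, up to sign, to $B$, and
$$du=-\iota_Xd\alpha.\tag{2}$$
Put $\Gamma=\{u=0\}\subset B$. By (2) and the contact condition, $du\ne0$ along $\Gamma$.

**Lemma 5.1.** *Let $(Y,\xi)$ be tight, satisfy $(*)$, and have a Legendrian regular fibre of twisting $0$. After an isotopy, one of the following holds.*

(i) *A fibred neighbourhood $V$ of a singular fibre contains a boundary-parallel mixed torus whose dividing slope is not a Farey neighbour of the meridian. Moreover, $Y\setminus V$ contains a Legendrian regular fibre of twisting $0$.*

(ii) *$\xi$ is invariant, and $\Gamma$ is nonempty and contains no cone point.*

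*Proof.* Take standard neighbourhoods of Legendrian singular fibres. Join vertical ruling curves on their boundaries to the given fibre by convex vertical annuli. The imbalance principle supplies bypasses. Attaching these repeatedly gives disjoint fibred neighbourhoods $V_i$ whose boundaries have two vertical dividing curves. Put each $\partial V_i$ in standard form, with vertical Legendrian divides and meridional rulings, so that $\xi$ is invariant near it.

We can make $\xi$ invariant on the complement $\pi^{-1}(\Sigma)$ of the $V_i$. This is the argument of [Gi, §4] and [H2, §4]; we recall it because $\Sigma$ may be nonorientable. Cut $\Sigma$ into a disc by arcs, so that the vertical annuli over the arcs end on Legendrian divides. Make these annuli convex. Their dividing sets miss the boundary, so by tightness they consist of core circles. By flexibility, we can make $\xi$ invariant near the annuli.

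What remains is a solid torus with vertical dividing curves. Take a convex meridian disc. Its dividing set consists of arcs, and it defines an invariant structure on this solid torus that is tight by Giroux's criterion. Cutting along the disc and applying Eliashberg's uniqueness theorem for the ball identifies $\xi$ with this structure, relative to the boundary.

Now factor $V_i$ into a standard Legendrian neighbourhood and basic slices, following the shortest increasing Farey path $v_0,v_1,\dots,v_k$ from its meridian to $\infty$. If two consecutive slices have opposite signs, the torus between them is mixed [H1]. Its slope is some $v_j$ with $j\ge2$, which is not adjacent to $v_0$ because the path is shortest. This gives (i).

Otherwise, the slices within each $V_i$ all have one sign. Let $a$ be the multiplicity of the core of $V_i$. A convex meridian disc has $a$ dividing arcs. The relative Euler class is dual to $\pm(v_k-v_1)$, where slopes are written as primitive vectors, so it evaluates to $\pm(a-1)$ on this disc. Thus the arcs cut off $a$ half-discs of the same sign.

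This configuration is symmetric under rotation of order $a$ and misses the centre. It therefore defines an invariant structure on $V_i=(D^2\times\mathbb R)/\mathbb Z$ with transverse core, which is tight by Giroux's criterion. Cutting along the disc again identifies it with $\xi|_{V_i}$. This gives (ii); the Legendrian divides show that $\Gamma\neq\emptyset$. ∎

**Lemma 5.2.** *If $(Y,\xi)$ is admissible and satisfies* (ii), *then $B=S^2$, $e\ge0$ and $e_0\ge-1$.*

*Proof.* **Step 1: some component of $\Gamma$ bounds a disc with at most one cone point.**

Choose a small $\varepsilon>0$ and a smooth odd function $h$ with $h'>0$ on $(-\varepsilon,\varepsilon)$ and $h=1$ on $[\varepsilon,\infty)$. Consider the invariant contact form $(h(u)/u)\alpha$, and apply (2) to it. Where $|u|\ge\varepsilon$, its Reeb field is $\pm X$. Where $|u|<\varepsilon$, its Reeb field preserves $|u|$ and is nowhere vertical. So every closed Reeb orbit either covers a fibre or projects, up to homotopy, to a nonzero multiple of a component of $\Gamma$.

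Suppose the claim fails. By van Kampen's theorem, every component of $\Gamma$ has infinite order in $\pi_1^{\rm orb}(B)$; for a one-sided component this uses $n\ge2$. The orbifold group is then infinite, so the fibres have infinite order in $\pi_1(Y)$. Hence no closed Reeb orbit is contractible, contradicting Lemma 2.1(c).

Choose an innermost such disc $\Delta$. Let $R$ be the component of $B\setminus\Gamma$ adjacent to $\partial\Delta$ on the outside.

**Step 2: $\Gamma=\partial\Delta$ and $B=S^2$.**

Over $R$, the plane field $\xi$ is a connection. Locally $\alpha=u\,d\theta+\beta$, and the curvature is
$$d(\beta/u)=u^{-2}(u\,d\beta+\beta\wedge du).$$
The numerator is nowhere zero, by the contact condition. So the curvature is an area density on $R$, with infinite area near every point of $\Gamma$ in the closure of $R$. The vertical torus over a two-sided simple closed curve in $R$ avoiding the cone points is linearly foliated. When the curve moves, the slope changes by the signed area swept out.

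Suppose $R$ is adjacent to a second component of $\Gamma$. Start with a curve parallel to $\partial\Delta$. Moving it towards $\partial\Delta$ changes the slope without bound in one direction. Pushing a finger towards the second component, avoiding the cone points, changes it without bound in the other direction. So one of these tori is foliated by meridians of the solid torus it bounds. Such a leaf is a Legendrian unknot with $\mathrm{tb}=0$, contradicting tightness.

Hence $\Gamma=\partial\Delta$ and $R=B\setminus\Delta$. The sign of $u$ orients the fibres over $R$, so $R$ is orientable. Therefore $B=S^2$.

**Step 3: $e\ge0$.**

Let $r_1,\dots,r_m\in(0,1)$ be the invariants of the cone points in $R$, where $m\geq n-1\ge2$. Choose the section so that these are the meridian slopes. The meridian of $\pi^{-1}(\Delta)$ then has slope
$$r_0=e-\sum_{i=1}^m r_i,\qquad\text{and}\qquad e_0=\lfloor r_0\rfloor.$$
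For every $A>0$ there is a disc of area $A$ in $R$ containing all $m$ cone points. Seen from the side of $\Delta$, the torus over its boundary has characteristic slope $-\sum r_i-A$. By tightness this is never $r_0$. Thus $e\ge0$.

**Step 4: $e_0\ge-1$.** A similar cut-and-round argument appears in [ACM].

First, no Legendrian knot that is isotopic in $\pi^{-1}(R)$ to a regular fibre has twisting $0$. To see this, pull back to the orbifold universal cover $\widetilde R\cong\mathbb R^2$. Over a closed disc in $\widetilde R$, Moser's theorem and a gauge transformation put the connection in the form $d\theta+\rho^2d\varphi$, in polar coordinates $(\rho,\varphi)$. This model embeds in $(S^3,\xi_{\rm std})$ with the fibres as mutually unlinked unknots. The assertion follows from Bennequin's inequality.

Since $R$ has infinite area, we can choose disjoint discs of areas $1-r_i$ about its cone points. The tori over their boundaries have slope 1. Perturb them to be convex, with two dividing curves and vertical rulings. Join consecutive tori by $m-1$ disjoint convex vertical annuli over $R$. Each annulus has two dividing arcs. These run from one end to the other, since otherwise Legendrian realization would give a core of twisting $0$.

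Cutting along the annuli and rounding edges gives a convex torus of slope $m-(m-1)=1$, by the edge-rounding formula ([H1]; see [MT, §4]). On its other side is a solid torus containing $\pi^{-1}(\Delta)$. Seen from that side, the dividing slope is $-1$ and the meridian is $r_0$. A perturbation of $\pi^{-1}(\partial\Delta)$ is a boundary-parallel convex torus of slope $\infty$. By (T1), $\infty\in(r_0,-1]$. This means that $r_0>-1$, so $e_0\ge-1$. ∎

**Lemma 5.3.** *Let $(Y,\xi)$ be admissible and satisfy* (i), *and let $W$ be an exact filling. Then there is an admissible $(Y',\xi')$, obtained by replacing $V$ with another solid torus, that has an exact filling $W'$ with $\chi(W')=\chi(W)-1$. The fibration of $Y\setminus V$ extends to a Seifert fibration of $Y'$, which has a Legendrian regular fibre of twisting $0$.*

*Proof.* Apply (T3) to the mixed torus. Then $\partial W^\circ=L\sqcup Y'$, where $L$ is a union of two solid tori. Their meridians are different, because exactly one is a Farey neighbour of the dividing slope. So $b_1(L)=0$.

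The round handle and a cobordism from $Y$ to $S^3$ form a connected Liouville cobordism $Z^\circ$ from $L\sqcup Y'$ to $S^3$. We have $W^\circ\cup Z^\circ\cong B^4$. If $L$ and $Y'$ lay in the same component of $W^\circ$, some loop in $B^4$ would meet $L$ transversely once, which is impossible.

Therefore $W^\circ=W_L\sqcup W'$. Gluing either component to $Z^\circ$ shows that the boundary of the other is admissible. By Lemma 2.1(b), $\chi(W_L)=1$. A round handle does not change the Euler characteristic, so $\chi(W')=\chi(W)-1$.

Suppose the new meridian in $Y'$ were the fibre. Then $Y'$ would be a connected sum of $n-1\ge1$ nontrivial lens spaces, with an extra summand $S^1\times S^2$ if $B=\mathbb{RP}^2$. Lemma 2.1(d) excludes this, so the fibration extends. The fibre of twisting $0$ in $Y\setminus V$ survives in $Y'$. ∎

**Proposition 5.4.** *An admissible Seifert rational homology sphere satisfying $(*)$ is $\pm M_p$ for some $p\ge2$.*

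*Proof.* By Proposition 4.1, Lemma 5.1 applies.

In case (ii), Lemma 5.2 gives $B=S^2$, $e>0$ and $e_0\ge-1$. As in [ACM], apply (S1) to $-Y$ to get
$$n-1\le n+e_0\le\frac{n+1}2.$$
So $n=3$, $e_0=-1$ and $Y=M_p$.

In case (i), an exact filling has $\chi(W)=1$. Lemma 5.3 gives an admissible $Y'$ with a filling of Euler characteristic $0$. By Lemma 2.1(b), $b_1(Y')\ge1$. Hence $B=S^2$ and $e(Y')=0$.

Suppose $Y'$ has at least three singular fibres, and apply Lemma 5.1 to it.

- In case (i), Lemma 5.3 gives an admissible Seifert space $Y''$ over $S^2$ with a filling of Euler characteristic $-1$. Then $b_1(Y'')\ge2$, which is impossible.
- In case (ii), Lemma 5.2 shows that the invariants of $Y'$ have sum $-e_0(Y')\le1$. But by (S2) they form at least two complementary pairs, so their sum is at least 2.

So $Y'$ has at most two singular fibres. It retains $n-1\ge2$ singular fibres of $Y$. Therefore $n=3$, and $e(Y')=0$ gives $r_1+r_2=1$ after renumbering.

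This relation survives reversal of orientation, so orient $Y$ with $e<0$. Then $e_0<-1-r_3$, so $e_0\le-2$. By (S1), $e_0=-2$ and the manifold is $-M_p$. ∎

## 6. The manifolds $\pm M_p$

The manifolds $\pm M_p$ are L-spaces [MT, §5.4], and their first homology has order $p^2$. We use Matkovič's theorem [Mat, Corollary 1.4]: *two tight contact structures on an L-space $M(e_0;r_1,r_2,r_3)$ are isotopic if their induced spin$^c$ structures are isomorphic.*

**Proposition 6.1.** *Neither $M_p$ nor $-M_p$ carries an admissible contact structure.*

*Proof.* Suppose $(Y,\xi)$ is admissible, with $Y=\pm M_p$, filling $W$ and cobordism $Z$. Put $W^*=Z\cup B^4$, so that $S^4=W\cup_YW^*$. Both pieces are rational homology balls.

For $U=W$ or $W^*$, let $S_U$ be the set of spin$^c$ structures on $Y$ that extend over $U$. It has $\sqrt{|H_1(Y)|}=p$ elements. The structure $\mathfrak s_\xi$ extends over both pieces, and $S^4$ has only one spin$^c$ structure. Hence
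$$S_W\cap S_{W^*}=\{\mathfrak s_\xi\}.\tag{3}$$

Let $P$ be the negative definite plumbing bounded by $-M_p=M(-2;\frac1p,\frac{p-1}p,\frac{p-1}p)$. Reverse the sign of its intersection form. The lattice then has a chain $v_1,\dots,v_{2p-1}$ of vectors of norm 2, and one more vector $w$ of norm $p$, adjacent to $v_p$. Adjacent vectors have product $-1$.

Glue $U$, suitably oriented, to $P$. Donaldson's diagonalization theorem gives a lattice embedding $\iota_U:H_2(P)\to\mathbb Z^{2p}$. Its class modulo automorphisms of $\mathbb Z^{2p}$ determines $S_U$. Indeed, every spin$^c$ structure on $Y$ extends over the simply connected plumbing $P$. So $S_U$ consists of the boundary restrictions of those spin$^c$ structures on $P$ whose Chern class is the pullback of a characteristic vector of $\mathbb Z^{2p}$. By (3), the classes of $\iota_W$ and $\iota_{W^*}$ are different.

We claim that any two different classes of embeddings are exchanged by an involution of the plumbing graph. Let $\epsilon_i$ be the standard basis of $\mathbb Z^{2p}$.

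- If $p\ge3$, the chain has length at least 5, so up to automorphism $v_i=\epsilon_i-\epsilon_{i+1}$. The products with $w$ force
$$w=k(\epsilon_1+\dots+\epsilon_p)+(k+1)(\epsilon_{p+1}+\dots+\epsilon_{2p}).$$
Since $w$ has norm $p$, we have $k\in\{0,-1\}$. Reversing the chain exchanges these two classes, by means of $\epsilon_i\mapsto-\epsilon_{2p+1-i}$.
- If $p=2$, the graph is $D_4$. Up to automorphism, the centre is $\epsilon_1-\epsilon_2$ and the leaves are $-\epsilon_1+\epsilon_3$, $-\epsilon_1-\epsilon_3$ and $\epsilon_2+\epsilon_4$. The class is determined by which leaf is the last one. So any two classes are exchanged by a transposition of leaves.

The involution is induced by an orientation-preserving diffeomorphism of $P$. Its boundary restriction $\tau$ exchanges $S_W$ and $S_{W^*}$. By (3), $\tau$ fixes $\mathfrak s_\xi$. By Matkovič's theorem, $\tau$ is isotopic to a contactomorphism of $(Y,\xi)$.

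Reglue $W$ to $Z$ by this contactomorphism. By Lemma 2.1(b), $W\cup_\tau W^*$ is again a homology 4-sphere, so it has one spin$^c$ structure. But now all $p\ge2$ elements of $\tau(S_W)=S_{W^*}$ extend over both sides. This is a contradiction. ∎

**Proof of Theorem A.** By Lemma 2.1(a), $Y$ is admissible. Suppose $Y\not\cong S^3$. By Lemma 2.1(d), $Y$ is neither a lens space nor $\mathbb{RP}^3\#\mathbb{RP}^3$, so it has a fibration satisfying $(*)$. Propositions 5.4 and 6.1 then contradict each other. ∎

## 7. Contractible domains: proof of Theorem B

The following lemma is a version of Dimitroglou Rizell's Lagrangian approximation theorem [DR], which was used in [DRG] to construct non-regular Lagrangian concordances. We give a direct proof of the version we need.

**Lemma 7.1.** *Let $K_-$ and $K_+$ be smoothly concordant knots in a closed contact 3-manifold $(M,\ker\alpha)$. For every sufficiently negative framing of $K_-$, there is an embedded Lagrangian annulus in the symplectization that is cylindrical over Legendrian knots $\Lambda_\pm$ near $\pm\infty$. Here $\Lambda_\pm$ is smoothly isotopic to $K_\pm$, and the contact framing of $\Lambda_-$ is the given one.*

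*Proof.* We will perturb a smooth concordance until it is tangent to a Liouville vector field, and then flow a Legendrian knot along that field.

On $\mathbb R_t\times M$ put $\lambda=e^t\alpha$, $\omega=d\lambda$ and $\Omega=e^{-t}\omega$. Choose a compatible cylindrical almost complex structure $J$, and use the product metric $\Omega(\cdot,J\cdot)$. Parametrize the concordance by an embedding
$$c:\mathbb R\times S^1\to\mathbb R\times M,\qquad c(s,\theta)=(s,\gamma_\pm(\theta))\quad\text{for }\pm s\gg0.$$
Initially take $\gamma_\pm$ Legendrian, so that the ends are totally real. Generically, $c$ has finitely many complex points $p_j$. After reparametrizing, their coordinates $\theta_j$ are distinct. Put $f=\Omega(c_s,c_\theta)$. Then $f(p_j)\ne0$.

Let $\chi:\mathbb R\times S^1\to[0,1]$ vanish near the complex points and equal 1 outside a compact set. For a function $g(\theta)$, set
$$c^g(s,\theta)=\exp_{c(s,\theta)}\big(g(\theta)\,\chi\,Jc_s\big).$$
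The vector $Jc_s$ is nowhere tangent to the annulus on the support of $\chi$. So if $g$ is $C^0$-small, $c^g$ is a graph over $c$ and is an embedding. It has cylindrical ends of the same knot types. The function $f$ associated with $c^g$ has the form
$$f^g=F_0(s,\theta,g)+g'\,F_1(s,\theta,g),\qquad F_0(s,\theta,0)=f,\quad F_1(s,\theta,0)=\chi|c_s|^2.\tag{4}$$
The smooth functions $F_0$ and $F_1$ are independent of $s$ on the ends, so all estimates below are uniform.

**Step 1: make $f$ nowhere zero on each line $\theta=\theta_j$.**

Choose small discs about the $p_j$, with disjoint projections to $S^1$, on which $f\neq0$. Take $\chi=1$ outside them. Choose $A$ with $A|c_s|^2>|f|$ everywhere. Choose $g$ very small in $C^0$, with
$$|g'|\le A,\qquad g(\theta_j)=0,\qquad g'(\theta_j)=A\operatorname{sign}f(p_j).$$
By (4), $f^g$ has constant sign on each line $\theta=\theta_j$.

On the support of $\chi$, the coordinate tangent vectors of $c^g$ are uniformly close to $c_s$ and $c_\theta+g'\chi Jc_s$. These are complex linearly independent, so no new complex points appear. Rename $c^g$ as $c$.

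**Step 2: make $f$ vanish transversely along finitely many lines $\theta=\mathrm{const}$, and nowhere else.**

Choose open intervals about the $\theta_j$ over whose closures $f$ is nowhere zero. Choose a new $\chi$ that equals 1 over a neighbourhood of the complementary intervals, and a new $A$ with $A|c_s|^2>2|f|$. On each complementary interval $[a,b]$, put
$$g=\frac AN\big(1-\cos N(\theta-a)\big),\qquad N(b-a)\in2\pi\mathbb Z,\quad N\gg0.$$
Put $g=0$ elsewhere. If there are no complex points, use this formula on the whole circle. Over $[a,b]$, equation (4) gives
$$f^g=f+A|c_s|^2\sin N(\theta-a)+O(1/N),$$
$$\partial_\theta f^g=NA|c_s|^2\cos N(\theta-a)+O(1).$$
At a zero of $f^g$, the sine has absolute value at most $\frac12+O(1/N)$. Hence $\partial_\theta f^g\ne0$ there when $N$ is large.

The function $g$ is $C^1$, and $f^g\ne0$ near $\theta=a$ and $\theta=b$. So a $C^1$-small smoothing of $g$ near these points creates no zeros. Rename $c^g$ as $c$.

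The zero set of $f$ is now a finite disjoint union of graphs over the $s$-axis, constant on the ends. Reparametrizing each circle $\{s\}\times S^1$ straightens these graphs. Therefore
$$c^*\omega=z(\theta)\,\kappa(s,\theta)\,ds\wedge d\theta,$$
where $z=\alpha(\gamma_-')$ and $\kappa$ is smooth and positive. We have $\kappa=e^s$ for $s\ll0$, and $\kappa=e^s\kappa_+(\theta)$ for $s\gg0$.

**Step 3: construct a Liouville field tangent to the annulus.**

Let $C$ be the image of $c$. Define
$$v(s,\theta)=\frac1{\kappa(s,\theta)}\int_{-\infty}^s\kappa(s',\theta)\,ds'>0,\qquad V=v\,c_s.$$
Then $c^*(\iota_V\omega)=z\kappa v\,d\theta$. This is a primitive of $c^*\omega$, and it equals $c^*\lambda$ for $s\ll0$.

Consider $\eta=\iota_V\omega-\lambda$, a section of $T^*(\mathbb R\times M)$ along $C$. Its pullback to $C$ is closed and vanishes on the negative end. So it equals $dh_0$ for a function $h_0$ on $C$ that vanishes on that end.

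On the negative end, $\eta=0$. On the positive end, $v=1+e^{-s}b(\theta)$ for some function $b$, so $\eta=b(\theta)\alpha$. Thus $\eta$ and $h_0$ are translation invariant there.

Extend $h_0$ to a tubular neighbourhood of $C$ with normal derivative prescribed by $\eta$, and cut off. This gives a function $h$ on $\mathbb R\times M$ with $dh=\eta$ along $C$. It vanishes for $t\ll0$ and is independent of $t$ for $t\gg0$.

Let $\psi$ be a cutoff function equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. For large $T$, put
$$\lambda'=\lambda+d\big(\psi(t-T)h\big).$$
Its Liouville field $V'$ has the following properties:

- $V'=\partial_t$ for $t\le-T$ and for $t\ge T+1$;
- $V'=V$ along $C\cap\{t\le T\}$;
- $V'=\partial_t+O(e^{-T})$ for $T\le t\le T+1$.

So for large $T$, the flow of $V'$ carries $\{-T\}\times\gamma_-$ along $C$ to $\{T\}\times\gamma_+$. It then carries it, transversely to the levels, to a knot isotopic to $\gamma_+$ in $\{T+1\}\times M$.

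**Step 4: flow a Legendrian knot.**

By compactness and transversality, following the flow lines from level $-T$ to level $T+1$ defines an embedding $\Phi:U\to M$ of a tubular neighbourhood $U$ of $\gamma_-$. Choose a Legendrian knot $\Lambda_-\subset U$ that is isotopic in $U$ to $\gamma_-$. Stabilizing inside $U$ realizes every sufficiently negative contact framing.

The flow lines of $V'$ through $\{-T\}\times\Lambda_-$ form a properly embedded annulus, because each crosses the levels $-T$ and $T+1$ exactly once. The form $\lambda'$ vanishes on $\Lambda_-$ and on $V'$, and the flow rescales it. So $\lambda'$ vanishes on the annulus, which is therefore Lagrangian for $d\lambda'=\omega$. Its positive end is the cylinder over the Legendrian knot $\Lambda_+=\Phi(\Lambda_-)$, which is isotopic to $K_+$. ∎

**Proof of Theorem B.** Give $H=S^1\times B^3$ its standard Weinstein structure. Every knot generating $H_1(S^1\times S^2)$ is smoothly concordant to $S^1\times\{pt\}$. This is the concordance light bulb theorem of Yildiz [Yi] and Davis–Nagel–Park–Ray [DNPR].

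Let $m$ be sufficiently negative. Apply Lemma 7.1 with $K_-=K$, contact framing $m+1$, and $K_+=S^1\times\{pt\}$. After translation, we obtain a Lagrangian annulus in a collar $[0,T]\times\partial H$ of the completion of $H$. It runs from $\Lambda_-$ to $\Lambda_+$ and is cylindrical near both ends.

Attach a Weinstein 2-handle to $H\cup([0,T]\times\partial H)$ along $\Lambda_+$, and call the result $Q$. Since $\Lambda_+$ is smoothly isotopic to $S^1\times\{pt\}$, the two handles cancel smoothly, so $\partial Q\cong S^3$. The contact structure on $\partial Q$ is fillable, hence standard. By the Gromov–Eliashberg–McDuff theorem, $Q$ embeds symplectically in $(\mathbb R^4,\omega_{\rm std})$.

The annulus and the core of the handle form an embedded Lagrangian disc $D\subset Q\setminus\operatorname{int}H$. Its boundary is $\Lambda_-$, and it is tangent to the Liouville field near its boundary. By the relative Lagrangian neighbourhood theorem, a neighbourhood of $H\cup D$ contains a symplectic copy of $H$ with a thin Weinstein 2-handle attached along $\Lambda_-$. This handle has framing $m$. So we have embedded a Weinstein structure on $W_m(K)$ symplectically in $\mathbb R^4$. Its boundary is a contact type integer homology sphere.

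For rational convexity we use the following theorem of Cieliebak and Eliashberg [CE2, Theorem 1.5(b)]. Let $(W,J)$ be a Stein domain and $\phi:W\to\mathbb C^n$ an embedding with $\phi^*i$ homotopic to $J$. Suppose $\phi$ is symplectic for some Weinstein structure in the homotopy class determined by $J$. Then $\phi$ is isotopic to a Stein deformation equivalence onto a rationally convex domain.

Our Weinstein structure is homotopic to one induced by a Stein structure [CE1, Chapter 13]. The condition on almost complex structures holds because $W_m(K)$ is contractible. So $W_m(K)$ is diffeomorphic to a strictly pseudoconvex, rationally convex domain in $\mathbb C^2$.

Finally, every knot in a closed orientable 3-manifold is homotopic to one with hyperbolic complement [My]. Choose such a $K$ generating $H_1(S^1\times S^2)$. By Thurston's hyperbolic Dehn surgery theorem, $\partial W_m(K)$ is hyperbolic for all sufficiently negative $m$. The volumes of these manifolds are smaller than that of the complement of $K$ and converge to it. Hence infinitely many of them are pairwise non-diffeomorphic. ∎

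## References

[ACM] A. Alfieri, A. Cavallo, I. Matkovič, *Brieskorn spheres and rational homology ball symplectic fillings*, arXiv:2605.13812.

[BO] F. Bogomolov, B. de Oliveira, *Stein small deformations of strictly pseudoconvex surfaces*, Contemp. Math. 207 (1997).

[CE1] K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and Back*, AMS, 2012.

[CE2] K. Cieliebak, Y. Eliashberg, *The topology of rationally and polynomially convex domains*, Invent. Math. 199 (2015).

[Ch] W. Chen, *Contact splitting of symplectic $\mathbb Q$-homology $\mathbb{CP}^2$*, Proc. Gökova Geometry-Topology Conference 2017.

[ChM] A. Christian, M. Menke, *A JSJ-type decomposition theorem for symplectic fillings of contact 3-manifolds*, arXiv:1807.03420.

[CM1] A. Cavallo, I. Matkovič, *Fillable structures on negative-definite Seifert fibred spaces*, arXiv:2604.28174.

[CM2] A. Cavallo, I. Matkovič, *Heegaard Floer homology and maximal twisting numbers*, arXiv:2604.28162.

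[Co] V. Colin, *Chirurgies d'indice un et isotopies de sphères dans les variétés de contact tendues*, C. R. Acad. Sci. Paris 324 (1997).

[CW] A. Cioba, C. Wendl, *Unknotted Reeb orbits and nicely embedded holomorphic curves*, arXiv:1609.01660.

[DG] F. Ding, H. Geiges, *A Legendrian surgery presentation of contact 3-manifolds*, Math. Proc. Cambridge Philos. Soc. 136 (2004).

[DNPR] C. Davis, M. Nagel, J. Park, A. Ray, *Concordance of knots in $S^1\times S^2$*, J. London Math. Soc. 98 (2018).

[Do] A. Donald, *Embedding Seifert manifolds in $S^4$*, Trans. Amer. Math. Soc. 367 (2015).

[DR] G. Dimitroglou Rizell, *Lagrangian approximation of totally real concordances*, arXiv:2408.16614.

[DRG] G. Dimitroglou Rizell, R. Golovko, *Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots*, arXiv:2409.00290.

[El] Y. Eliashberg, *Filling by holomorphic discs and its applications*, London Math. Soc. Lecture Note Ser. 151 (1990).

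[Gh] P. Ghiggini, *On tight contact structures with negative maximal twisting number on small Seifert manifolds*, Algebr. Geom. Topol. 8 (2008).

[Gi] E. Giroux, *Structures de contact sur les variétés fibrées en cercles au-dessus d'une surface*, Comment. Math. Helv. 76 (2001).

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[GZ] H. Geiges, K. Zehmisch, *Symplectic cobordisms and the strong Weinstein conjecture*, Math. Proc. Cambridge Philos. Soc. 153 (2012).

[H1] K. Honda, *On the classification of tight contact structures I*, Geom. Topol. 4 (2000).

[H2] K. Honda, *On the classification of tight contact structures II*, J. Differential Geom. 55 (2000).

[IM] A. Issa, D. McCoy, *Smoothly embedding Seifert fibered spaces in $S^4$*, Trans. Amer. Math. Soc. 373 (2020).

[Mas] P. Massot, *Geodesible contact structures on 3-manifolds*, Geom. Topol. 12 (2008).

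[Mat] I. Matkovič, *Classification of tight contact structures on small Seifert fibered L-spaces*, Algebr. Geom. Topol. 18 (2018); arXiv:1601.05059.

[Mc] D. McDuff, *The structure of rational and ruled symplectic 4-manifolds*, J. Amer. Math. Soc. 3 (1990).

[MT] T. Mark, B. Tosun, *On contact type hypersurfaces in 4-space*, arXiv:2008.02755.

[My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993).

[NS] S. Nemirovski, K. Siegel, *Rationally convex domains and singular Lagrangian surfaces in $\mathbb C^2$*, Invent. Math. 203 (2016).

[Yi] E. Z. Yildiz, *A note on knot concordance*, Algebr. Geom. Topol. 18 (2018).
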